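# Exact Fluctuation-Dissipation Plot in the Striped Phases of the Two-Dimensional Dipolar Ising Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The violation of the fluctuation-dissipation theorem (FDT) in the square-lattice Ising model with exchange and dipolar interactions is determined rigorously, for the infinite lattice and the untruncated interaction. We treat low temperatures and the ranges $0.46\le\delta\le1.02$ and $1.6\le\delta\le2$ of the ratio of the couplings, which lie on the two sides of the known dynamical crossover. We first prove that the system orders in stripes of width one and two respectively, with amplitude $m$. We then prove that after a quench the autocorrelation $C$ decays to zero, and that the response to a weak random field approaches $TM/h=1-\max(C,m^2)$ for long waiting times, uniformly in the observation time. Hence the violation factor is exactly $X=1$ for $C>m^2$ and $X=0$ for $C<m^2$. No growth law or scaling form is assumed.

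---

In an ultrathin film with perpendicular anisotropy, exchange favors a uniform magnetization while dipolar forces oppose it. The compromise is a pattern of stripes, whose slow relaxation has often been compared with that of glasses [1,2]. The simplest model of such a film is

$$H=-\delta\sum_{\langle i,j\rangle}\sigma_i\sigma_j+\sum_{(i,j)}\frac{\sigma_i\sigma_j}{r_{ij}^3},\tag{1}$$

with spins $\sigma_i=\pm1$ on the square lattice. The first sum is over nearest neighbors and the second over all pairs, each counted once.

Numerical work indicates stripes of width $w=1$ for $0.43\lesssim\delta\lesssim1.26$ and of width $w=2$ for $1.26\lesssim\delta\lesssim2.2$ [2,3]. The rigorous results on stripes concern zero temperature. For large $\delta$, stripes minimize (1) among configurations with straight walls [4,5]. They are true ground states, near the ferromagnetic threshold, if the exponent 3 is replaced by one larger than 4 [6]. We know of no proof of stripe order for (1) at $T>0$. The long-range Pirogov-Sinai theory of Park requires an exponent larger than 7 [7], and the recent contour methods of Ref. [8] concern couplings that are ferromagnetic at large distances.

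Aging is probed by quenching from infinite temperature to $T=1/\beta$ and measuring

$$C(t+t_w,t_w)=\langle\sigma_0(t+t_w)\,\sigma_0(t_w)\rangle .\tag{2}$$

In a copy of the system a field $h\epsilon_i$, with independent random signs $\epsilon_i$, is switched on at the waiting time $t_w$. One then records

$$M(t+t_w,t_w)=\overline{\langle\epsilon_0\,\sigma_0(t+t_w)\rangle},\tag{3}$$

where the bar averages over the signs. The violation factor $X$ of Cugliandolo and Kurchan [9] is read from the limiting parametric plot

$$TM/h=\int_C^1X(C')\,dC' .\tag{4}$$

Simulations suggest logarithmic aging below $\delta_c\simeq1.35$ and algebraic aging above it [2,10]. Stariolo and Cannas [11] measured (4) on a $30\times30$ lattice and found evidence that $X\to0$ on both sides. (The thresholds they quote are twice those of Ref. [2], so their couplings 2 and 4 appear to correspond to $\delta=1$ and 2 here.) For coarsening ferromagnets $X=0$ is supported by simulations and approximate theories [12], but it fails for the Ising chain at $T=0$ [13].

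Two general results are closest to ours. Cugliandolo, Dean and Kurchan [14] bounded the violation by the entropy production. This gives the FDT for short time differences and leaves $X$ undetermined in the aging regime. Franz, Mézard, Parisi and Peliti [15] used the equilibration of the free energy to relate $X$ to the static overlap distribution. They assume stochastic stability and the existence of the function $X(C)$.

In this work we derive the whole plot from the Hamiltonian. We use heat-bath dynamics, in which spin $i$ flips at rate $c_i=[1+e^{\beta\nabla_iH}]^{-1}$. Here $\nabla_if(\sigma)=f(\sigma^i)-f(\sigma)$, and $\sigma^i$ is $\sigma$ with spin $i$ reversed. The system lives on a torus of $N$ sites, with couplings summed over images, and $N\to\infty$ is always taken first. Let $\mu_t$ be the law at time $t$ in zero field, $\pi$ the Gibbs measure and $S$ the relative entropy. Then

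$$\Delta(t)=\limsup_{N\to\infty}S(\mu_t|\pi)/N$$

is the excess free energy per site in units of $T$. A *stripe* means any of the $4w$ perfect horizontal or vertical patterns of width $w$.

**Theorem 1.** *Let $0.46\le\delta\le1.02$ and $w=1$, or $1.6\le\delta\le2$ and $w=2$. There is $T_0(\delta)>0$ such that the following holds for $0<T<T_0$.*

*(a) Every translation-invariant Gibbs state is a mixture of pure states with magnetization $\langle\sigma_i\rangle=m\,a_i$, where $a$ is a stripe. The amplitude $m>0$ depends only on $\delta$ and $T$, and $1-m$ is exponentially small in $1/T$.*

*(b) The system ages. With $q=m^2$,*

$$\lim_{t\to\infty}\lim_{t_w\to\infty}C=q,\qquad\lim_{t\to\infty}C=0\ \text{ for every }t_w,\tag{5}$$

*where the inner limit may be read as either lim sup or lim inf.*

*(c) If $t_w\to\infty$ and $h\to0$ with $\Delta(t_w)/h^2\to0$, then*

$$\sup_{t\ge0}\Big|\frac ThM(t+t_w,t_w)-1+\max\{C(t+t_w,t_w),\,q\}\Big|\to0 .\tag{6}$$

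*The condition holds whenever $h\ge(\ln t_w)^{-1/5}$, and in particular if $t_w\to\infty$ before $h\to0$.*

By (5) and continuity in $t$, each curve passes through all values $0<C\le1$. Equation (6) therefore gives $X=0$ on the whole interval $0<C<q$, and fixes the height of the plateau at $1-m^2$.

We first reduce (b) and (c) to two equilibrium properties. Let $\mathcal L$ and $P_t$ be the generator and semigroup, with a superscript $h$ when the field is on. The letters $K$ and $c$ denote positive constants that may change from line to line. Three standard facts about summable couplings will be used.

(F1) The norm $\|\nabla_iP^h_t\sigma_j\|_\infty$ is bounded by a summable function of $i-j$, uniformly in $\epsilon$, in $|h|\le1$ and in bounded $t$. Finite-time averages converge as $N\to\infty$ and are continuous in $h$ and in the initial configuration. At a fixed time after the quench, the covariance of two spins vanishes at large distance [16, Ch. I].

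(F2) For a translation-invariant state $\mu$ on $\mathbb Z^2$, the excess free energy $e(\mu)\ge0$, per site and in units of $T$, is lower semicontinuous. It vanishes exactly on Gibbs states [17, Ch. 15]. If $\mu$ is a local limit of translation-invariant measures on tori, subadditivity of the entropy gives $e(\mu)\le\limsup S/N$.

(F3) Every Gibbs state $\nu$ is reversible, and $P_t\sigma_0$ converges in $L^2(\nu)$ to the pure-state magnetization $m_0=\nu(\sigma_0|\text{tail})$ [16, Ch. IV].

For a fixed integer period $p$, let $\bar\sigma_\ell$ be the mean of the $\ell^2$ spins on $p\{0,\dots,\ell-1\}^2$. The two properties are:

(A) $\nu(m_0^2)=q$ for every translation-invariant Gibbs state $\nu$.

(B) If the states $\mu_\ell$ are translation invariant and $\ell^2e(\mu_\ell)$ stays bounded as $\ell\to\infty$, then $\liminf\mu_\ell(\bar\sigma_\ell^2)\ge q$.

Property (B) says that a bounded free energy per block cannot destroy the order inside a large block.

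**Theorem 2.** *For any $\delta$ and $T>0$ at which (A) and (B) hold with some $p$ and $q$, statements (b) and (c) hold with that $q$.*

The proof rests on the entropy production. For a law $\mu$ evolving with or without the field, put $f=\mu(\sigma)c_i(\sigma)$ and $f'=\mu(\sigma^i)c_i(\sigma^i)$. The entropy relative to the corresponding Gibbs measure decreases at the rate $\sum_iI_i$, where

$$I_i=\frac12\sum_\sigma(f-f')\ln\frac f{f'}\ \ge\ \sum_\sigma\frac{(f-f')^2}{f+f'} .$$

Each term on the right is at least $x(f-f')-x^2(f+f')/4$, for any $x$. Schwarz's inequality and the choice $x=\nabla_i\Phi$ give, for any function $\Phi$,

$$\sum_\sigma|f-f'|\le\sqrt{2I_i},\qquad\sum_iI_i\ge2\mu(\mathcal L\Phi)-\frac12\sum_i\mu\big(c_i(\nabla_i\Phi)^2\big).\tag{7}$$

The first lemma is a quantitative form of the equilibration arguments of Refs. [15,18].

**Lemma 1.** *For all $\delta$ and $T>0$, $\Delta(t)\le K\ln\ln t/\sqrt{\ln t}$ for large $t$.*

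*Proof.* Divide the torus into squares $\Lambda$ of side $\ell$; the $o(N)$ leftover sites do not matter. Let $S_\Lambda$ be the mean relative entropy of the conditional laws of $\mu_t$ and $\pi$ in $\Lambda$, given the other spins. The entropy of $\mu_t$ is at least the sum of the conditional entropies of the squares. Each square interacts with its exterior with an energy at most $K\ell\ln\ell$. Hence

$$S(\mu_t|\pi)\le\sum_\Lambda S_\Lambda+KN\,\frac{\ln\ell}{\ell} .$$

The conditional Gibbs measure is within a factor $e^{K\ell^2}$ of the uniform one, and the rates are bounded below. The logarithmic Sobolev inequality is stable under bounded perturbations [19], so $S_\Lambda\le e^{K\ell^2}\sum_{i\in\Lambda}I_i$. Integrating in time, we get $\Delta(t)\le K\ell^{-1}\ln\ell+K\exp(-te^{-K\ell^2})$. Take $\ell=\lfloor c\sqrt{\ln t}\rfloor$ with $c$ small. ∎

This proves the last sentence of (c). By (F2), it also shows that all limit points of $\mu_t$ are translation-invariant Gibbs states.

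Next put $A=\sum_i\epsilon_i\sigma_i$ and $\mathcal P(\lambda)=\limsup_N N^{-1}\overline{\ln\pi(e^{\lambda A})}$.

**Lemma 2.** *Under (B), $\mathcal P(\lambda)\le\frac12(1-q)\lambda^2+o(\lambda^2)$ as $\lambda\to0$.*

*Proof.* Let $\mathcal B$ be the convolution with $(\mathcal B\sigma)_0=\bar\sigma_\ell$, and let $\Pi=\mathcal B^*\mathcal B$, so that $0\le\Pi\le1$. Write $A=(\Pi\epsilon)\cdot\sigma+\epsilon\cdot(1-\Pi)\sigma$.

The first term is bounded by $\sum_i|(\Pi\epsilon)_i|$, whose mean is at most $N/\ell$. For the second we use Jensen's inequality, $\cosh x\le e^{x^2/2}$ and $(1-\Pi)^2\le1-\Pi$. The result is

$$\overline{\ln\pi(e^{\lambda A})}\le\frac{|\lambda|N}\ell+\ln\pi(e^Y),\qquad Y=\frac{\lambda^2}2\sum_i\big[1-(\mathcal B\sigma)_i^2\big].$$

The measure $\mu\propto e^Y\pi$ is translation invariant and satisfies $0\le\ln\pi(e^Y)=\mu(Y)-S(\mu|\pi)$. Passing to a local limit, we obtain a state with $e(\mu)\le\lambda^2/2$ and

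$$\mathcal P(\lambda)\le|\lambda|/\ell+\tfrac12\lambda^2\,[1-\mu(\bar\sigma_\ell^2)] .$$

Take $\ell=\lceil k/|\lambda|\rceil$, apply (B) as $\lambda\to0$, and then let $k\to\infty$. ∎

*Proof of Theorem 2.* Write $\theta=\beta h$, and abbreviate (2) and (3) as $C(t)$ and $M(t)$. For a translation-invariant Gibbs state let $C_\nu(t)=\nu(\sigma_0P_t\sigma_0)$. By (F3) and (A), $C_\nu(2\tau)=\nu((P_\tau\sigma_0)^2)$ decreases to $q$. These states form a compact set, so Dini's theorem gives

$$\eta(\tau)=\sup_\nu C_\nu(2\tau)-q\to0\qquad(\tau\to\infty).$$

It suffices to consider sequences of pairs $(t_w,h)$ along which $\mu_{t_w}$ converges to some $\nu$.

We begin with bounded times. Since $c_i^h-c_i=-2\theta\epsilon_i\sigma_ic_i(1-c_i)+O(\theta^2)$, Duhamel's formula and (F1) give, uniformly for bounded $t$,

$$C(t)\to C_\nu(t),\qquad\frac{M(t)}\theta\to-\int_0^t\nu\big[2\sigma_0c_0(1-c_0)\nabla_0P_s\sigma_0\big]ds=1-C_\nu(t).\tag{8}$$

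The last equality is the equilibrium FDT: detailed balance turns the integrand into $\nu(\sigma_0\mathcal LP_s\sigma_0)$. As $C_\nu\ge q$, this proves (6) for bounded $t$, and also the first limit in (5).

Next we show that the response stays on the plateau at all later times. The quantity

$$\mathcal F(t)=N^{-1}\overline{S(\mu_{t_w}P_t^h|\pi)}-\theta M(t)$$

differs by a constant from the mean entropy per site relative to the Gibbs measure in the field. It therefore decreases, and $\limsup_N\mathcal F(0)=\Delta(t_w)$. Apply (7) at time $s$ with $\Phi=\theta P_s^hA$. The mean of $\mathcal L^h\Phi$ is then $N\theta M'(2s)$, so

$$\mathcal F(0)-\mathcal F(\tau)\ge\theta M(2\tau)-\frac{\theta^2}2\int_0^\tau\overline{\Big\langle c_0^h\Big(\sum_j\epsilon_j\nabla_0P_s^h\sigma_j\Big)^2\Big\rangle}\,ds .$$

By (F1) and translation invariance, the integrand tends to

$$\sum_i\nu[c_i(\nabla_iP_s\sigma_0)^2]=-\frac d{ds}C_\nu(2s).$$

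Together with (8), this gives

$$\mathcal F(0)-\mathcal F(\tau)\ge\tfrac12\theta^2\,[1-C_\nu(2\tau)]-o(\theta^2).\tag{9}$$

Thus the fast relaxation already releases almost all the free energy that Lemma 2 allows.

The entropy inequality gives $\mathcal F(t)\ge(\lambda-\theta)M(t)-\mathcal P(\lambda)$ for every $\lambda$, in the limit $N\to\infty$. Choose $\lambda=(1\pm\kappa)\theta$ with $\kappa>0$. For all $t\ge\tau$, the monotonicity of $\mathcal F$, Eq. (9) and Lemma 2 yield

$$\pm\kappa\frac{M(t)}\theta\le\frac{(1-q)(1\pm\kappa)^2}2-\frac{1-q-\eta(\tau)}2+\frac{\Delta(t_w)}{\theta^2}+o(1),$$

with an error independent of $t$. Consequently

$$\sup_{t\ge\tau}\Big|\frac{M(t)}\theta-(1-q)\Big|\le\frac\kappa2+\frac{\eta(\tau)}{2\kappa}+o(1).\tag{10}$$

It remains to see that $C$ does not return above $q$. For this we adapt the idea of Ref. [14]. For $t\ge2\tau$ put $u_s=P_s\sigma_0$ and $\Psi(s)=\mu_{t_w+s}(u_su_{t-s})$, so that $\Psi(0)=C(t)$. Differentiation gives

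$$\Psi'(s)=\frac12\sum_{i,\sigma}(f-f')\,\nabla_iu_s(\sigma)\,[u_{t-s}(\sigma)+u_{t-s}(\sigma^i)] .$$

All the $I_i$ are equal, and their time integral after $t_w$ is at most $S(\mu_{t_w}|\pi)/N$. So (7) and (F1) give $|\Psi(\tau)-C(t)|\le K_\tau\sqrt{\Delta(t_w)}$, with $K_\tau$ independent of $t$.

By the Markov property, $\Psi(\tau)$ is the mean of the product of $u_\tau$ at the times $t_w+\tau$ and $t_w+t-\tau$. The laws at both times approach the set of translation-invariant Gibbs states. Schwarz's inequality then gives

$$\sup_{t\ge2\tau}C(t)\le q+\eta(\tau)+o(1).\tag{11}$$

Use (8) for $t\le2\tau$, and (10) and (11) for $t\ge2\tau$. Letting $\tau\to\infty$ and then $\kappa\to0$ proves (6).

Finally, fix $t_w$ and $\tau$. Choose times $t\to\infty$ that realize $\limsup|C(t)|$ and along which $\mu_{t_w+t-\tau}$ converges to some $\nu$. By the ergodic theorem, $\bar\sigma_\ell$ converges in $L^2(\nu)$ to the conditional expectation of $\sigma_0$ on a subfield of the tail. By (A) and (B) this limit has the same norm as $m_0$, so it equals $m_0$.

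In $C(t)=\langle\sigma_0(t_w)\,u_\tau(\sigma(t_w+t-\tau))\rangle$ we may therefore replace $u_\tau$ by $\bar\sigma_\ell$. The limiting error is at most $\sqrt{\eta(\tau)}+\|\bar\sigma_\ell-m_0\|_{L^2(\nu)}$. Translation invariance moves the block average to the time $t_w$, so the new expression is bounded by $\mu_{t_w}(\bar\sigma_\ell^2)^{1/2}$. This vanishes as $\ell\to\infty$, by (F1) and spin-flip symmetry. Letting $\tau\to\infty$ completes (5). ∎

We now turn to the equilibrium problem, starting with the ground states. We follow the Fourier method of Luttinger and Tisza [20], supplemented for $w=2$ by inequalities that hold only for discrete spins. Put $x=\cos k_1$, $y=\cos k_2$ and $s=x+y$. The coupling $J$ in (1) has the transform

$$\hat J=D-2\delta s,\qquad D(k)=\sum_{j\ne0}|j|^{-3}\cos(k\cdot j).$$

The wave vectors of the stripes form the finite set $\mathcal K$ on which $\{x,y\}=\{1,w-2\}$. There $\hat J$ takes a common value $\hat J_0$. If $\sigma$ equals a stripe $a$ outside a finite set, its excitation energy is

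$$E(\sigma)=\tfrac12(\sigma-a)\cdot(J-\hat J_0)(\sigma-a).\tag{12}$$

Fix a radius $r\ge4$. A site is a *defect* if $\sigma$ agrees with no stripe on the square of radius $r$ around it. Otherwise that stripe is the *label* of the site.

**Lemma 3.** *For $\delta$ as in Theorem 1, $E(\sigma)$ is at least $c$ times the number of defects.*

*Proof.* Write $|j|^{-3}$ as a superposition of Gaussians and use Jacobi's triple product:

$$D=\frac2{\sqrt\pi}\int_0^\infty\!\sqrt t\,\Big[\prod_{n\ge1}(1-e^{-2nt})^2(\alpha_n+\gamma_nx)(\alpha_n+\gamma_ny)-1\Big]dt,$$

where $\alpha_n=1+e^{-(4n-2)t}>\gamma_n=2e^{-(2n-1)t}$. Let $v=xy-|s|+1$, which equals $(1\mp x)(1\mp y)\ge0$ for $\pm s\ge0$. Then

$$(\alpha_n+\gamma_nx)(\alpha_n+\gamma_ny)=\big[\alpha_n^2+\alpha_n\gamma_ns+\gamma_n^2(|s|-1)\big]+\gamma_n^2v .$$

The bracket is positive, increasing and convex in $s\in[-2,2]$. It follows that

$$D\ge F(s)+\kappa(s)\,v,\tag{13}$$

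where $F=D|_{v=0}$ is convex and $\kappa=\partial_vD|_{v=0}$ is positive and increasing. The same formula shows that $2\kappa(0)=F'(0^+)-F'(0^-)$, and that all derivatives of $F$ are nonnegative on $(0,2)$.

Poisson summation along one axis gives, up to additive constants,

$$F(1+\cos k)=(\pi-k)^2+2\sum_{n\ge1}e_n\cos nk,\qquad F(\cos k-1)=2\sum_{n\ge1}f_n\cos nk$$

for $0\le k\le\pi$. In terms of the Bessel function $K_1$,

$$e_n=\frac{8\pi}n\sum_{l\ge1}lK_1(2\pi ln),\qquad f_n=\frac{4\pi}n\sum_{l=1,3,\dots}lK_1(\pi ln).$$

The values $K_1(\pi n)=0.03391,\ 9.87\times10^{-4},\ 3.42\times10^{-5},\ 1.27\times10^{-6}$ for $n=1,\dots,4$ give

$$e_1=0.02487,\quad e_2=1.6\times10^{-5},\quad f_1=0.4274,\quad f_2=0.0062,\quad f_3=1.4\times10^{-4}.$$

Since $e^zK_1(z)$ decreases, the later terms obey $e_{n+1}\le e^{-2\pi}e_n$ and $f_{n+1}\le e^{-\pi}f_n$. To the digits shown,

$$F'(0^-)=2\sum_n n^2f_n=0.907,\qquad F'(0^+)=2+2e_1-\dots=2.050,\qquad F'(1)=\pi+2e_1-\dots=3.1913.$$

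In particular $\kappa(0)>0.56$.

We claim that (12) is bounded below by a quadratic form whose symbol is at least

$$c\,[(s-w+1)^2+v].\tag{14}$$

For $w=1$ this follows from (13) and convexity, because $F'(0^-)<2\delta<F'(0^+)$.

For $w=2$ write $F(s)-F(1)-F'(1)(s-1)=(s-1)^2g(s)$. On $(0,2)$ we have $g(s)=\int_0^1(1-z)F''(1+z(s-1))\,dz$, so $g'''\ge0$. Thus $g$ lies above its quadratic Taylor polynomial at $s=0$. Using $(\pi-k)^2=2s+s^2/3+\dots$, the three coefficients are

$$\pi-\frac{\pi^2}4,\qquad2+\pi-\frac{\pi^2}2,\qquad\frac{13}3+\pi-\frac{3\pi^2}4 .$$

The term $e_1$ drops out, and the other $e_n$ change these numbers by less than $10^{-4}$. Hence

$$g(s)\ge0.674+0.206s+0.072s^2\qquad(0\le s\le2).\tag{15}$$

For $s\le0$, convexity gives $(s-1)^2g(s)\ge0.674$. This proves (14) at $\delta_2=F'(1)/2=1.5957$. Since $E$ is affine in $\delta$, it remains to treat $\delta=2=\delta_2+\lambda$, where $0.404<\lambda<0.405$.

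For Ising spins and a unit lattice vector $\hat e$ we have $(\sigma_i-\sigma_{i+l\hat e})(\sigma_i-\sigma_{i+n\hat e})\ge0$. The sum over $i$ has the symbol

$$t_{l,n}=1-\cos lk-\cos nk+\cos(l-n)k .$$

For $(l,n)=(1,-1)$, $(1,4)$ and $(4,5)$, each product vanishes on every stripe of width two, for both axes $\hat e$. Subtracting these symbols from $\hat J-\hat J_0$ can therefore only lower (12). For each axis we subtract

$$(\lambda-0.035)\,t_{1,-1}+0.013\,t_{1,4}+0.0045\,t_{4,5}=-2\lambda x+Q(x),$$

$$Q(x)=(2\lambda+0.07)x^2+0.142x^3-0.14x^4-0.072x^5 .$$

Since $Q(1)=2\lambda$, the remaining symbol is at least

$$(s-1)^2g(s)+\kappa(s)v+Q(1)-Q(x)-Q(y).\tag{16}$$

On $[-1,1]$, $Q'$ has the sign of $x$ and $Q''\ge-0.52$.

If $s<0$, one of $x,y$ is negative. Then $Q(x)+Q(y)\le Q(-1)+Q(1)$ with $Q(-1)<0.67$, so (16) exceeds $0.004$.

If $s\ge0$, the combination $Q(1)-Q(x)-Q(y)+Q(s-1)$ is an integral of $Q''$ over a rectangle of area $v$. It is therefore at least $-0.52v$. Moreover

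$$Q(s-1)=(s-1)^2\,(2\lambda-0.14+0.206s+0.076s^2-0.072s^3).$$

By (15), expression (16) is at least

$$(s-1)^2(0.004-0.004s^2+0.072s^3)+0.04v\ \ge\ 0.003(s-1)^2+0.04v .$$

This establishes (14).

Now let $B$ be the finite-range convolution with symbol $\hat B=(s-w+1)^2+(xy-w+2)^2$, which vanishes exactly on $\mathcal K$. Put $d=B\sigma$. Expression (14) dominates $c\hat B^2$, so $E\ge c\sum_id_i^2$.

If $d\equiv0$ for some spin configuration, its Fourier transform is supported on $\mathcal K$. Being bounded, it has the form $\sigma_i=f(i_1)+f'(i_2)$, where both functions change sign under a shift by $w$. Both $f+f'$ and $f-f'$ then equal $\pm1$, so $f(i_1)f'(i_2)\equiv0$ and $\sigma$ is a stripe. By compactness, every defect lies within a bounded distance of a site with $d_i\ne0$. Since $d_i$ takes finitely many values, the lemma follows. ∎

At positive temperature there is an obstacle. Horizontal and vertical stripes are related only by a rotation, so their free energies must be compared in regions of arbitrary shape. The dipolar energy across a boundary of length $\ell$ can be of order $\ell\ln\ell$, more than the cost of a wall. We will show that the logarithm cancels.

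First we express the interaction through the defects. The function $\hat J$ is smooth away from $k=0$, since the $n$th differences of $J$ decay as $|j|^{-3-n}$. Choose a real even trigonometric polynomial $\hat U$ that matches $\hat J-\hat J_0$ to high order at each point of $\mathcal K$. We have $\hat B\ge c\,\mathrm{dist}(k,\mathcal K)^4$, so the order can be chosen to make

$$\hat W=(\hat J-\hat J_0-\hat U)/2\hat B^2$$

of class $C^6$ away from the origin. Near the origin, $\hat W$ is a smooth multiple of $\hat J$ plus a smooth function. Hence $|W(j)|\le K(1+|j|)^{-3}$, and (12) becomes

$$E=\sum_i\phi_i+\sum_{i,j}W(i-j)\,d_id_j,\qquad\phi_i=\tfrac12\sigma_i(U\sigma)_i .\tag{17}$$

We take $r$ larger than the ranges of $U$ and $B$. Then $\phi_i$ and $d_i$ vanish unless $i$ is a defect.

From now on distances are in the maximum norm, and two sets *touch* if their distance is at most one. Surround each defect by the square of radius $R>2r$. A *contour* $\Gamma$ is a connected component of the union of these squares, together with the spins on it. Let $|\Gamma|$ be its number of defects and $\bar\Gamma$ its support with the holes filled. For an outermost contour we call $\bar\Gamma$, with the spins on it, an *island*.

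The usual geometric facts hold [21]. The label is constant along the border of each hole and of the exterior. Configurations equal to a stripe far away correspond to finite families of non-touching contours with matching labels. At most $K^n$ contours have $|\Gamma|=n$ and $0\in\bar\Gamma$, and their diameters are at most $Kn$.

For a finite set $V$, call a field $\psi$ *admissible* if $\psi=2W*d'$, where $d'$ vanishes on $V$ and is bounded by the largest possible value of $|d_i|$. Such fields include those created by contours outside $V$. The ensemble $(a,V,\psi)$ consists of the configurations equal to $a$ far away in which every contour has $\bar\Gamma\subset V$ and diameter less than $n$. The weight is

$$\exp\Big[-\beta(E+\psi\cdot d)-u\sum_\Gamma|\Gamma|\Big],$$

and the partition function is $Z_a(V,\psi)$. The cutoff $n$ and the parameter $u\ge0$ are auxiliary.

Equation (17) makes sense for any family of non-touching contours, whether or not the labels match. The interaction of $\Gamma$ with the other contours and with $\psi$ is at most $K|\Gamma|/R$, with $K$ independent of $R$. Lemma 3 applies to the configuration whose only contour is $\Gamma$. We can thus fix $R$ so that deleting $\Gamma$ always lowers $E+\psi\cdot d$ by at least $c_0|\Gamma|$, with $c_0>0$. Put

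$$\zeta=c_0\beta/2,\qquad\omega_u=e^{-u-\zeta/2},\qquad b(V)=\sum_{i\in V}\mathrm{dist}(i,V^c)^{-2}.$$

In the next lemma and its proof, constants do not depend on $\beta$, $n$, $u$ or $V$.

**Lemma 4.** *For large $\beta$ the following hold for all $n$, $u$, finite volumes and admissible fields.*

*(i) The probability that given distinct contours all occur is at most $\prod e^{-(\zeta+u)|\Gamma|}$.*

*(ii) Let $O_i$ be $\sigma_i$, $d_i$ or the indicator that $i$ is a defect. There is an even function $G\ge0$ with $\sum_jG(j)\le\omega_u$ such that $|\mathrm{Cov}(d_i,d_j)|\le G(i-j)$ and*

$$|\langle O_i\rangle_{a,V,\psi}-\langle O_i\rangle_{a,V',\psi'}|\le\sum_{j\in V\triangle V'}G(i-j)+\sum_{j\in V\cap V'}G(i-j)\,|\psi_j-\psi_j'| .\tag{18}$$

*(iii) $Z_{a'}(V,\psi)\le e^{b(V)}Z_a(V,\psi)$ for any two stripes $a,a'$.*

*Proof.* We use induction on the cutoff, in the spirit of Pirogov-Sinai theory [21]. For $n=1$ there are no contours. Assume (iii) for the cutoff $n-1$.

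To prove (i), fix $\Gamma$ and all contours not contained in $\bar\Gamma$, and sum over the contents of the holes of $\Gamma$. Deleting $\Gamma$ extracts a factor of at most $e^{-(c_0\beta+u)|\Gamma|}$.

Let $V_1,V_2,\dots$ be the holes, without the sites that touch $\Gamma$. With everything else fixed, the sum over one hole is a partition function in $V_l$ with an admissible field. Its contours have diameter less than $n-1$. By (iii), we may change the labels of the holes, one at a time, to the exterior label of $\Gamma$. The resulting terms are weights of allowed configurations with the same contours outside $\bar\Gamma$.

The cost of this change is $\exp\sum_lb(V_l)$. Because $\Gamma$ is connected, at most $Kk|\Gamma|$ sites of $\bar\Gamma$ lie within distance $k$ of it. Hence $\sum_lb(V_l)\le K|\Gamma|\le\zeta|\Gamma|$ for large $\beta$. Removing the given contours in turn, innermost first, proves (i).

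For (ii) we use a two-replica random-cluster representation, of the kind introduced in Ref. [22]. Take independent samples $\sigma,\sigma'$ of the two ensembles and put $t_j=d_j(\sigma)-d_j(\sigma')$. Their joint weight is a factor symmetric in the two replicas at each site, times

$$\prod_{\{j,l\}}\exp[-\beta W(j-l)t_jt_l]\ \prod_j\exp[-\tfrac12\beta(\psi_j-\psi_j')t_j] .$$

For each factor $e^z$ with $z>0$, open the bond $\{j,l\}$, or mark the site $j$, independently with probability $1-e^{-2z}$. The factor becomes $2\sinh z$ if this happens and $e^{-|z|}$ in all other cases.

Link two islands, from either replica, if they touch or are joined by an open bond. The cluster of $i$ consists of the islands within distance $r$ of $i$ and all islands connected to them by links. Suppose it has no marked site and avoids $V\triangle V'$. Exchanging its islands between the replicas reverses $t$ on the cluster, which preserves all weights and the cluster itself. It also interchanges $O_i(\sigma)$ and $O_i(\sigma')$. So only the complementary event contributes to (18).

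Similarly, for identical ensembles $\mathrm{Cov}(d_i,d_j)=\frac12\langle t_it_j\rangle$ receives contributions only when the cluster of $i$ contains $j$.

Either event requires a chain of linked islands from $i$ to the relevant site $j$. A shortest chain has distinct islands and distinct bonds. By (i), the sum over chains is bounded as stated in (ii), with

$$G=K\beta\sum_{k\ge1}(G_1*G_2)^{*k},\qquad G_1(j)=K\beta\big(|W(j)|+\mathbf 1_{|j|\le r}\big),\qquad G_2(j)=2\!\!\sum_{\bar\Gamma\ni0,j}\!\!e^{-(\zeta+u)|\Gamma|}.$$

Since $\sum G_1\le K\beta$ and $\sum G_2\le Ke^{-\zeta-u}$, statement (ii) follows for large $\beta$.

To prove (iii), note that by (18) the zero-field averages have limits $\langle O_i\rangle_a$ as $V\uparrow\mathbb Z^2$, independent of the sequence of volumes. These limits respect the lattice symmetries and spin reversal. The symmetries act transitively on the stripes. For $w=1$ and $w=2$, those that fix a given stripe also act transitively on the sites. Hence the defect density depends on neither $i$ nor $a$, and

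$$\langle\sigma_i\rangle_a=m\,a_i,\qquad\langle d_i\rangle_a=m\,(Ba)_i=0 .\tag{19}$$

The second identity removes the logarithm, as follows.

In a large box containing $V$, with zero field, condition on the islands not contained in $V$. The other spins form an ensemble $(a,V'',\psi)$. Here $V''$ is $V$ without the sites touching those islands, and $\psi=2W*(d\,\mathbf 1_{(V'')^c})$ is admissible. An island that contributes to $V\setminus V''$ touches the boundary of $V$, so (i) gives $\langle|V\setminus V''|\rangle\le Kb(V)$.

For $j\in V$, consider the part of $\psi_j$ generated in $V^c$. By (19), its mean vanishes as the box grows. By (ii), its variance is at most

$$K\sum_{l\notin V}W(j-l)^2\le K\,\mathrm{dist}(j,V^c)^{-4}.$$

The part generated in $V\setminus V''$ has total absolute value at most $K|V\setminus V''|$. Hence $\sum_{j\in V}\langle|\psi_j|\rangle\le Kb(V)$ in the limit, and (18) gives

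$$\sum_{i\in V}|\langle O_i\rangle_{a,V,0}-\langle O_i\rangle_a|\le K\omega_u\,b(V).\tag{20}$$

Now $\ln Z_a(V,0)$ is the integral, from $u$ to $\infty$, of the mean number of defects. By (20) it equals $|V|$ times a constant independent of $a$, with an error at most $K\omega_0b(V)$.

An admissible field satisfies $|\psi_j|\le K/\mathrm{dist}(j,V^c)$, and it remains admissible when scaled down. Taylor's formula, together with (19), (20) and (ii), yields

$$\Big|\ln\frac{Z_a(V,\psi)}{Z_a(V,0)}\Big|\le K\beta\sum_{j\in V}|\langle d_j\rangle_{a,V,0}|+\beta^2\omega_0\sum_{j\in V}\psi_j^2\le K\beta^2\omega_0\,b(V).$$

Since $\beta^2\omega_0\to0$ as $\beta\to\infty$, this proves (iii) and closes the induction. ∎

*Proof of Theorem 1.* Set $u=0$ and remove the cutoff, which is inactive in any fixed $V$ for large $n$. Equation (19) still holds, and (i) gives $1-m\le Ke^{-\zeta}$. We verify (a), (A) and (B), with $p=4$ and $q=m^2$.

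For a translation-invariant state $\mu$, let $\rho_n(\mu)$ be the density of defects that belong to contours with at least $n$ defects, infinite contours included. By (i), in a box $V$,

$$\Big\langle\exp\sum_{|\Gamma|\ge n}|\Gamma|\Big\rangle_{a,V,0}\le\prod_{\bar\Gamma\subset V,\ |\Gamma|\ge n}\big(1+e^{(1-\zeta)|\Gamma|}\big)\le\exp\big(|V|e^{-n}\big).$$

Restrict $\mu$ to a slightly smaller box and complete the configuration with $a$. The entropy of this measure relative to the ensemble is at most $|V|e(\mu)+o(|V|)$. The event defining $\rho_n$ is local, so the entropy inequality gives

$$\rho_n(\mu)\le e(\mu)+e^{-n}.\tag{21}$$

Let $a^{(n)}(i)$ be the exterior label of the outermost contour with $|\Gamma|<n$ and $i\in\bar\Gamma$. If there is none, let it be the label of $i$, or a fixed stripe translated to $i$ when $i$ is a defect. This is a local function of the spins. It changes neither under $n\to n+1$ nor on passing to a neighboring site, unless a defect counted in $\rho_n$ lies within distance $Kn$. By (21), that exception has probability at most

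$$Kn^2\,[e(\mu)+e^{-n}].\tag{22}$$

Consider first a translation-invariant Gibbs state $\nu$, so that $e(\nu)=0$. By the Borel-Cantelli lemma, all contours are finite and each site lies in finitely many sets $\bar\Gamma$. Moreover $a^{(n)}(i)$ converges to a stripe $a$ independent of $i$. This stripe is unaffected by changing finitely many spins, so it is tail measurable.

Condition on $a$ and on the islands not contained in a box $\Lambda$. This fixes all spins outside $\Lambda$, and by the Gibbs property the rest form an ensemble $(a,V'',\psi)$. As $\Lambda\uparrow\mathbb Z^2$, almost surely $V''\uparrow\mathbb Z^2$, and the bounded field $\psi$ tends to zero at each site. By (18), the conditional mean of $\sigma_i$ tends to $m\,a_i$. Therefore $\nu(\sigma_i|\text{tail})=m\,a_i$, which proves (a) and (A). The ergodic limit of $\bar\sigma_k$ is tail measurable and $a$ has period 4, so also $\bar\sigma_k\to m\,a_0$ in $L^2(\nu)$.

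Now let $e(\mu_\ell)=O(\ell^{-2})$. By (F2) we may assume that $\mu_\ell$ converges to a Gibbs state $\nu$. To compare $a^{(n)}(0)$ with $a^{(n)}(i)$ for $|i|\le4\ell$, raise the index from $n$ to $\lceil\ell^{1/4}\rceil$, move from $0$ to $i$ in at most $8\ell$ steps, and lower the index again. Summing (22) over these steps gives

$$\mu_\ell\big(a^{(n)}(i)\ne a^{(n)}(0)\big)\le Ke^{-n/2}+O(\ell^{-1/2}).$$

For fixed $k$, $\bar\sigma_\ell$ differs by $O(k/\ell)$ from the mean of the translates of $\bar\sigma_k$ by $4\{0,\dots,\ell-1\}^2$. These translations fix every stripe. If $\xi_n=\pm1$ denotes the value of the stripe $a^{(n)}(0)$ at the origin, we obtain

$$\limsup_{\ell\to\infty}\mu_\ell\big(|\bar\sigma_\ell-m\xi_n|\big)\le\nu\big(|\bar\sigma_k-m\xi_n|\big)+Ke^{-n/2}.$$

The right side vanishes as $k,n\to\infty$. Hence $\mu_\ell(\bar\sigma_\ell^2)\to m^2$, which is (B). Theorem 2 now gives (b) and (c). ∎

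In summary, we have proved stripe order, aging and the broken-line form of the FDT plot for the dipolar Ising model, in intervals containing $\delta=1$ and $\delta=2$. The proof also explains why the two dynamical regimes gave the same $X$ in Ref. [11]. Fast thermal fluctuations release, to leading order, all the free energy that a weak random field makes available. The later motion of the walls then cannot add to the response at order $h$, whatever its growth law.

The result has three limitations. We have not estimated $T_0$, so we make no claim about the simulated temperature $T=0.5$. For other values of $\delta$ the conclusion is conditional on (A) and (B). Finally, (6) requires $h^2\gg\Delta(t_w)$, and the opposite order of limits, $h\to0$ at fixed $t_w$, remains open.

---

[1] K. De'Bell, A. B. MacIsaac and J. P. Whitehead, Rev. Mod. Phys. **72**, 225 (2000).

[2] S. A. Cannas, P. M. Gleiser and F. A. Tamarit, arXiv:cond-mat/0502403.

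[3] A. B. MacIsaac, J. P. Whitehead, M. C. Robinson and K. De'Bell, Phys. Rev. B **51**, 16033 (1995).

[4] A. Giuliani, J. L. Lebowitz and E. H. Lieb, Phys. Rev. B **74**, 064420 (2006).

[5] D. Fermi and A. Giuliani, arXiv:2203.01249.

[6] A. Giuliani and R. Seiringer, Commun. Math. Phys. **347**, 983 (2016).

[7] Y. M. Park, Commun. Math. Phys. **114**, 187 and 219 (1988).

[8] L. Affonso, R. Bissacot, E. O. Endo and S. Handa, arXiv:2105.06103; E. O. Endo, H. Wang, L. Zhang and L. Zhang, arXiv:2612.03294.

[9] L. F. Cugliandolo and J. Kurchan, Phys. Rev. Lett. **71**, 173 (1993).

[10] J. H. Toloza, F. A. Tamarit and S. A. Cannas, Phys. Rev. B **58**, R8885 (1998).

[11] D. A. Stariolo and S. A. Cannas, Phys. Rev. B **60**, 3013 (1999), arXiv:cond-mat/9903136.

[12] A. Barrat, Phys. Rev. E **57**, 3629 (1998); L. Berthier, J.-L. Barrat and J. Kurchan, Eur. Phys. J. B **11**, 635 (1999). For recent simulations with long-range ferromagnetic couplings see P. Saha, S. Puri and V. Banerjee, arXiv:2506.14214.

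[13] C. Godrèche and J. M. Luck, J. Phys. A **33**, 1151 (2000); E. Lippiello and M. Zannetti, Phys. Rev. E **61**, 3369 (2000).

[14] L. F. Cugliandolo, D. S. Dean and J. Kurchan, Phys. Rev. Lett. **79**, 2168 (1997).

[15] S. Franz, M. Mézard, G. Parisi and L. Peliti, J. Stat. Phys. **97**, 459 (1999).

[16] T. M. Liggett, *Interacting Particle Systems* (Springer, 1985).

[17] H.-O. Georgii, *Gibbs Measures and Phase Transitions*, 2nd ed. (de Gruyter, 2011).

[18] R. Holley, Commun. Math. Phys. **23**, 87 (1971).

[19] R. Holley and D. Stroock, J. Stat. Phys. **46**, 1159 (1987).

[20] J. M. Luttinger and L. Tisza, Phys. Rev. **70**, 954 (1946).

[21] S. A. Pirogov and Ya. G. Sinai, Theor. Math. Phys. **25**, 1185 (1975); M. Zahradník, Commun. Math. Phys. **93**, 559 (1984); S. Friedli and Y. Velenik, *Statistical Mechanics of Lattice Systems* (Cambridge University Press, 2017), Ch. 7.

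[22] L. Chayes, J. Machta and O. Redner, J. Stat. Phys. **93**, 17 (1998).
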